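# Singular quasiconformal maps on subspaces: the sharp exceptional dimension, and rigidity for small dilatation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $2\le n<N$. We construct quasiconformal homeomorphisms of $\mathbb R^N$ that map all of $\mathbb R^n$, apart from an exceptional set, onto a set of arbitrarily small dimension. The exceptional set can have Hausdorff dimension arbitrarily close to $N(n-1)/(N-1)$, and this value is sharp. In particular, Gehring's inverse absolute continuity problem has a negative answer in every dimension $n\ge2$. We also prove that the answer is positive when the dilatation is close to $1$, which settles a question of Ntalampekos and Romney.

## 1. Introduction

Throughout, $2\le n<N$, and we identify $\mathbb R^n$ with $H=\mathbb R^n\times\{0\}\subset\mathbb R^N$. An embedding $f$ is *quasisymmetric* if there is a homeomorphism $\eta$ of $[0,\infty)$ such that $|a-x|\le t|b-x|$ implies $|f(a)-f(x)|\le\eta(t)|f(b)-f(x)|$.

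### Previous results

Tukia [Tu] showed that a quasisymmetric map of the line can send the complement of a set of small dimension onto a set of small dimension. For $n\ge2$, the best results known to me are the following.

* Romney [Ro] answered questions of Heinonen and Semmes [HS]. For each $\varepsilon>0$ he constructed a quasisymmetric map of $[0,1]^n$ onto a metric space that sends a set of full measure to a set of dimension at most $\varepsilon$. In a second version, the target has finite $\mathcal H^n$-measure and the set has almost full measure.
* Qiu and Wang [QW] showed that the exceptional null set in Romney's theorem can have dimension at most $n-1+\varepsilon$, and that $n-1$ cannot be lowered. Their targets are also abstract metric spaces. Assouad's theorem embeds such targets in a Euclidean space, but not in one of prescribed dimension.
* Gehring asked whether a quasiconformal map of $\mathbb R^{n+1}$ can send a subset of $H$ of positive measure to an $\mathcal H^n$-null set. Väisälä [V2, 5.10] asked the same for quasisymmetric embeddings $\mathbb R^n\to\mathbb R^N$. Ntalampekos and Romney [NR] constructed such maps for $n=2$. They left open the case $n\ge3$, whether the image can have dimension less than $1$, and whether such maps can have dilatation close to $1$ [NR, Question 1].

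### New results

Put
$$s_*=\frac{N(n-1)}{N-1}=n-1+\frac{n-1}{N-1}\in(n-1,n).$$

**Theorem A.** *Let $s_*<\alpha\le n$ and $p\ge1$.*

*(i) There are a quasiconformal homeomorphism $F$ of $\mathbb R^N$ and a Borel set $S\subset H$ with $\mathcal H^\alpha(S)=0$ such that*
$$|F(z)-F(x)|\le C_x|z-x|^p\qquad\text{for all }x\in H\setminus S,\ |z-x|\le1. \tag{1}$$
*In particular, $F(H\setminus S)$ has Hausdorff and packing dimension at most $n/p$.*

*(ii) For every $\varepsilon>0$ there are a Lipschitz quasiconformal homeomorphism $F$ of $\mathbb R^N$ and a Borel set $S\subset H$ with Hausdorff content $\mathcal H^\alpha_\infty(S\cap[0,1]^n)<\varepsilon$ for which (1) holds.*

**Theorem B.** *If $f:[0,1]^n\to\mathbb R^N$ is a quasisymmetric embedding and $\dim_HS\le s_*$, then $\mathcal H^n(f([0,1]^n\setminus S))>0$.*

Taking the infimum over all quasisymmetric embeddings $f$ into $\mathbb R^N$ and all $S$ with $\dim_HS\le\alpha$, we obtain
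$$\inf\dim_Hf([0,1]^n\setminus S)=\begin{cases}n,&\alpha\le s_*,\\0,&\alpha>s_*.\end{cases}$$
For hyperplanes the threshold is $n-1/n$.

The case $N=n+1$ of Theorem A realizes both of Romney's theorems by quasiconformal maps of $\mathbb R^{n+1}$. Theorem A also solves the problems of Gehring and Väisälä for all $2\le n<N$. Letting $N\to\infty$ recovers the result of Qiu and Wang quoted above.

The dilatation in Theorem A must tend to infinity with $p$, because $F^{-1}$ is locally Hölder continuous. It is remarked in [NR] that images of arbitrarily small dimension are excluded by [HK, Theorem A]. That lower bound depends on the dilatation, so there is no conflict.

Our last theorem answers [NR, Question 1] affirmatively, in every codimension.

**Theorem C.** *There is $K_0=K_0(n,N)>1$ with the following property. If $F$ is a $K_0$-quasiconformal homeomorphism of $\mathbb R^N$ and $\Sigma\subset\mathbb R^N$ is an $n$-dimensional $C^1$ submanifold, then*
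$$\liminf_{z\to x}\frac{|F(z)-F(x)|}{|z-x|}>0\qquad\text{for }\mathcal H^n\text{-a.e. }x\in\Sigma.$$
*Consequently $\mathcal H^n(F(E))>0$ whenever $E\subset\Sigma$ and $\mathcal H^n(E)>0$.*

### Methods and standard facts

The idea of shrinking the middle of a cube and stretching a thin collar is from [Ro]. The idea of folding the collar is from [NR], which builds on [Bi]. We add two ingredients. The first is a piecewise affine version of the Nash–Kuiper corrugations [Na, Ku], which resets the distortion after each step (§3). The second is a folding that fills a definite fraction of the available $N$-dimensional volume, which produces the exponent $s_*$ (§4).

Theorem B is a length–volume argument. Theorem C follows a function of the derivative along the heat flow, in the spirit of the Bellman function method [PV].

We use the following facts. For (Q1)–(Q3) see [V1, He].

* **(Q1)** A $K$-quasiconformal homeomorphism of $\mathbb R^N$ is quasisymmetric with $\eta(t)=C\max(t^a,t^{1/a})$, where $C,a$ depend only on $N,K$.
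* **(Q2)** A sequence of $K$-quasiconformal homeomorphisms of $\mathbb R^N$ that converges at two points to distinct limits has a subsequence converging locally uniformly to a $K$-quasiconformal homeomorphism.
* **(Q3)** The $1$-quasiconformal homeomorphisms of $\mathbb R^N$ are similarities.
* **(Q4)** If $X\subset\mathbb R^N$ is porous and $f:X\to\mathbb R^N$ is quasisymmetric, then $f(X)$ is porous [V3]. Bounded porous sets have upper box dimension less than $N$ [Lu].

## 2. Moves

In §§2–5 we fix $s\in(s_*,n)$, and constants may depend on $n,N,s$. Write $m=N-n$ and $z=(x,y)\in\mathbb R^n\times\mathbb R^m$.

A *box* is a closed axis-parallel rectangular box in $\mathbb R^N$ **whose centre lies in $H$**. A *cube* is a box $Q$ with equal sides, of length $\ell(Q)$. We write $\tau Q$ for the concentric dilate, and put $\mathbf Q=[-1,1]^N$.

A *move* on a box $P$ consists of:

* a bi-Lipschitz homeomorphism $\Psi$ of $\mathbb R^N$ that is the identity outside the interior of $P$;
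* a countable family of boxes in $P$, called *cells*, which have disjoint interiors and cover $P\cap H$ up to an $\mathcal H^s$-null set.

Note that $\Psi(P)=P$. A move can be transported to any other box by conjugating with a diagonal affine map. Homotheties preserve its bi-Lipschitz constant.

**Gluing.** Suppose that $L$-bi-Lipschitz homeomorphisms $\Psi_j$ are the identity outside pairwise disjoint open sets $U_j$. Then the bijection equal to $\Psi_j$ on $U_j$ and to the identity elsewhere is $L$-bi-Lipschitz. To see this, split the segment between two points at boundary points of the sets $U_j$ containing them, and argue likewise for the inverse.

We can therefore *refine* a move $\Psi$ by applying uniformly bi-Lipschitz moves in its cells. These glue to a map $\Psi'$, and $\Psi\circ\Psi'$, together with all the new cells, is again a move.

**Whitney cubes.** Let $\Delta\subset H$ be a compact convex $n$-dimensional polytope. Put $d(x)=\operatorname{dist}(x,H\setminus\Delta)$ and
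$$U(\Delta,t)=\{(x,y):|y|<t\,d(x)\},\qquad 0<t\le1.$$
Take the maximal dyadic $n$-cubes $q\subset H$ with $\sqrt N\,\ell(q)<t\inf_qd$, and thicken them to cubes of $\mathbb R^N$. We call these the Whitney cubes of $U(\Delta,t)$. They lie in $U(\Delta,t)$, have disjoint interiors, and cover the interior of $\Delta$.

Those of side $r$ lie within $C_tr$ of $\partial\Delta$, so there are at most $C_t(\operatorname{diam}\Delta/r)^{n-1}$ of them. Since $s>n-1$, we have $\mathcal H^s(\partial\Delta)=0$ and
$$\sum\ell(Q)^s\le C_t(\operatorname{diam}\Delta)^s. \tag{2}$$
After a linear change of coordinates in $H$, the same argument tiles the interior of $\Delta$ by copies $x_j+r_j\Pi$ of any given parallelepiped $\Pi$, with $\sum r_j^s<\infty$. By subdividing, we can make $\sup r_j$ as small as we like.

Let $\mathcal G$ be the group of linear maps of $\mathbb R^N$ that have positive determinant and fix $H$ pointwise. It is connected.

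**Lemma 1.** *Given $T\in\mathcal G$, $\Delta$ and $t$, there is a bi-Lipschitz homeomorphism of $\mathbb R^N$ that is the identity outside $U(\Delta,t)$ and equals $T$ on $U(\Delta,t')$ for some $t'\in(0,t)$.*

*Proof.* Fix a Lipschitz function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put
$$Y(x,y)=\chi\Big(\frac{|y|}{t\,d(x)}\Big)(0,y)$$
on $U(\Delta,t)$, and $Y=0$ elsewhere. This map is continuous and has bounded derivative on $U(\Delta,t)$, so it is Lipschitz. If $T$ is close to $I$, the map $\mathrm{id}+(T-I)Y$ works, with $t'=t/2$.

By connectedness, every $T\in\mathcal G$ is a finite product of elements close to $I$. Compose the corresponding maps. This works because, for any $t'$, each element of $\mathcal G$ maps $U(\Delta,t'')$ into $U(\Delta,t')$ when $t''$ is small enough. ∎

Call a finite set $\mathcal T$ of invertible matrices *realizable* if there is a move $\Psi$ on $\mathbf Q$ whose cells are cubes with $\sum\ell(Q)^s<\infty$, and such that $\Psi$ is affine on each cell with linear part in $\mathcal T$. Refinement gives a product rule: if $\mathcal T$ and the sets $\mathcal T_T$ ($T\in\mathcal T$) are realizable, then so is $\{TT':T\in\mathcal T,\ T'\in\mathcal T_T\}$.

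**Lemma 2.** *(a) For $T\in\mathcal G$, the set $\{T\}$ is realizable.*

*(b) Let $\xi_1,\dots,\xi_n$ be a basis of $H^*$ and let $\nu\notin H$. Let $T_r^\pm$ ($1\le r\le n$) be any matrices of positive determinant with*
$$T_r^\pm x=x\pm\xi_r(x)\nu\qquad(x\in H).$$
*Then the set of these $2n$ matrices is realizable.*

Such matrices always exist, since $m\ge1$.

*Proof.* Part (a) follows from Lemma 1 and (2), with $\Delta=\mathbf Q\cap H$.

For (b), choose $T_0\in\mathcal G$ with $T_0^{-1}\nu\in H^\perp$. By (a) and the product rule, we may replace $T_r^\pm$ by $T_0^{-1}T_r^\pm$. So assume $\nu\in H^\perp$. Put
$$\Pi=\{x\in H:\max_r|\xi_r(x)|\le1\},\qquad\phi=(1-\max_r|\xi_r|)_+,\qquad R=2(1+|\nu|).$$
The parallelepiped $\Pi$ is the union of $2n$ non-overlapping convex polytopes $\Delta_r^\pm$, on which $\phi=1\pm\xi_r$.

Let $\Theta$ be the time-one map of the Lipschitz vector field $\phi(x)\chi(|y|/R)\nu$. It is bi-Lipschitz and is the identity outside $\operatorname{int}\Pi\times\{|y|<R\}$. For $|y|\le1$ it equals $z+\phi(x)\nu$. On $\Delta_r^\pm\times\{|y|\le1\}$ it is therefore affine. Its linear part $\Theta_r^\pm$ there has determinant $1$ and agrees with $T_r^\pm$ on $H$. Hence $(\Theta_r^\pm)^{-1}T_r^\pm\in\mathcal G$.

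Choose $t$ so small that the disjoint sets $U(\Delta_r^\pm,t)$ lie in $\{|y|<1\}$. Precompose $\Theta$ with the maps that Lemma 1 gives for these sets and these elements of $\mathcal G$. The result is affine with linear part $T_r^\pm$ on some $U(\Delta_r^\pm,t')$. Take the Whitney cubes of these sets as cells.

Finally, tile $(-1,1)^n$ by sets $x_j+r_j\Pi$ with $r_j<1/R$ and $\sum r_j^s<\infty$, and glue the corresponding homothetic copies of this construction. ∎

## 3. Resetting the distortion

**Lemma 3.** *For every invertible matrix $A$ there are a realizable set $\mathcal T$ and a number $\sigma>0$ such that all singular values of all the matrices $AT$, $T\in\mathcal T$, lie in $(\sigma,2\sigma)$.*

*Proof.* Let $\lambda=\|A\|$. There are linear forms $\zeta_1,\dots,\zeta_n$ on $H$ with
$$\lambda^2|x|^2-|Ax|^2=\sum_j\zeta_j(x)^2\qquad(x\in H).$$
Given an invertible $A'$ and a form $\zeta$, choose $\nu$ so that $A'\nu$ is a unit vector orthogonal to $A'H$. Choose a basis $\xi_1,\dots,\xi_n$ of $H^*$ all of whose elements are very close to $\zeta$. The matrices of Lemma 2(b) then satisfy
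$$|A'T_r^\pm x|^2=|A'x|^2+\xi_r(x)^2\qquad(x\in H).$$
Apply this to $A$ and $\zeta_1$, then to each resulting matrix and $\zeta_2$, and so on. By the product rule we get a realizable set of matrices $T$ for which the quadratic form $|ATx|^2$ on $H$ is as close to $\lambda^2|x|^2$ as we wish.

For each such $T$, choose $T'\in\mathcal G$ so that $\lambda^{-1}ATT'$ maps $H^\perp$ isometrically onto $(ATH)^\perp$. The orientation of this isometry is chosen to make $\det T'>0$. All singular values of $ATT'$ are then close to $\lambda$. Use Lemma 2(a) and take $\sigma=2\lambda/3$. ∎

An injective map $f$ is *$M$-regular* on a cube $Q$, with *scale* $\sigma>0$, if $f|_Q$ is $C^2$ and
$$\sigma|v|\le|Df(z)v|\le M\sigma|v|,\qquad\ell(Q)\|D^2f(z)\|\le M\sigma\qquad(z\in Q,\ v\in\mathbb R^N).$$

Regularity behaves well under composition. Suppose also that $g$ is $M'$-regular on $Q'$ with scale $\sigma'$, and that $g(Q')\subset Q$. Comparing volumes gives $\sigma'\ell(Q')\le\ell(Q)$. The chain rule then shows that
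$$f\circ g\ \text{ is }2MM'^2\text{-regular on }Q'. \tag{3}$$

**Lemma 4.** *For every $M$ there is $C_M$ with the following property. If $f$ is $M$-regular on $Q$, there is a $C_M$-bi-Lipschitz move $\Psi$ on $Q$ whose cells are cubes $Q'$ with $\sum\ell(Q')^s\le C_M\ell(Q)^s$, and such that $f\circ\Psi$ is $2$-regular on every cell.*

*Proof.* Normalize so that $\ell(Q)=1$ and $f$ has scale $1$. Then $Df$ takes values in the compact set $\mathcal K$ of matrices with singular values in $[1,M]$. For fixed $(\mathcal T,\sigma)$, the conclusion of Lemma 3 is an open condition on $A$. So $\mathcal K$ is covered by finitely many open sets $O_i$, on each of which one pair $(\mathcal T_i,\sigma_i)$ works.

Divide $Q\cap H$ into $k^n$ equal $n$-cubes and thicken them to cubes. On each of these, $Df$ oscillates by at most $M\sqrt N/k$. For large $k=k(M)$, its values there lie in a single $O_i$, by the Lebesgue number lemma. In that cube apply a copy of the move realizing $\mathcal T_i$.

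On each resulting cell $Q'$, the singular values of $D(f\circ\Psi)$ lie in $(\sigma_i,2\sigma_i)$. Since $\Psi$ is affine on $Q'$,
$$\ell(Q')\|D^2(f\circ\Psi)\|\le k^{-1}M\max_{T\in\mathcal T_i}\|T\|^2\le\sigma_i$$
when $k$ is large. The number $k$ and the finitely many model moves depend only on $M$, which gives $C_M$. ∎

## 4. Efficient folding

In the next lemma the bi-Lipschitz constant of the move may depend on $k$, but $C$ does not.

**Lemma 5.** *Let $k\ge2$ be an integer, $\delta=k^{-m}$, and $\Gamma=\operatorname{diag}(\delta^{-1},1,\dots,1)$. Let $P$ be a box with sides $(\delta,1,\dots,1)$. There is a move $\Psi$ on $P$ whose cells are cubes $Q$ with*
$$\sum\ell(Q)^s\le Ck^{N(n-1)-(N-1)s},$$
*and such that $\Gamma\circ\Psi$ is affine and $C$-regular on each cell. Here $C$ is independent of $k$.*

*Proof.* Let $a,b\in(0,\infty)^N$ and $\mu>0$. Say that a move $\Psi$ on $P$ is in *state* $(a,b,\mu)$ if:

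* each cell has sides $\lambda a_1,\dots,\lambda a_N$, where $\lambda$ depends on the cell, and $\sum\lambda^s\le C\mu$;
* on each cell, $\Gamma\circ\Psi$ is affine with linear part $V\operatorname{diag}(b_j/a_j)$, where $V$ depends on the cell and $\|V^{\pm1}\|\le C$.

Thus $a$ records the shape of a cell, and $b$ records the shape of its image up to bounded distortion. The identity, with the single cell $P$, is in the state
$$a=(\delta,1,\dots,1),\qquad b=(1,\dots,1),\qquad\mu=1.$$

We use three refinements. Each increases $C$ by a factor independent of $k$, and the number of refinements will depend only on $n,N$. In any state all cells are homothetic, so copies of one move transported to them are uniformly bi-Lipschitz.

**Cut in direction $i\le n$.** Divide each cell into $k$ equal boxes in direction $i$. This divides $a_i$ and $b_i$ by $k$, and multiplies $\mu$ by $k$.

**Swap $i\le n$ with $l>n$.** This is allowed when $b_i\le b_l\le b_j$ for all $j\le n$, $j\ne i$. It interchanges $b_i$ and $b_l$, and leaves $a$ and $\mu$ unchanged.

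To construct it, use Lemma 2(b) with $\nu=e_l$ and the basis $\xi_i=x_i$, $\xi_r=x_i+x_r$ ($r\ne i$). Complete the matrices $T=T_r^\pm$ by setting $Te_l=\mp e_i$, and $Te_j=e_j$ for $j>n$, $j\ne l$. Since $\xi_r(e_i)=1$, we have $\det T=1$. This gives a move on $\mathbf Q$ that does not depend on $k$. Transport it to each cell. The new cells have sides proportional to $a$, and $\sum\lambda^s$ is multiplied by a constant.

Let $b'$ be $b$ with $b_i$ and $b_l$ interchanged. The new linear parts are
$$V\operatorname{diag}(b)\,T\operatorname{diag}(a)^{-1}=VV'\operatorname{diag}(b'_j/a_j),\qquad V'=\operatorname{diag}(b)\,T\operatorname{diag}(b')^{-1}.$$
We compute
$$V'e_i=\frac{b_i}{b_l}e_i\pm e_l,\qquad V'e_l=\mp e_i,\qquad V'e_j=e_j\pm\xi_r(e_j)\frac{b_l}{b_j}e_l\quad(j\le n,\ j\ne i),$$
and $V'$ fixes the other basis vectors. Its entries are bounded by $1$ and its determinant is $1$. So $V'$ and its inverse are bounded, as required.

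**Thin by $\rho\in(0,1)$.** This multiplies $a_{n+1},\dots,a_N$ by $\rho$, and leaves $b$ and $\mu$ unchanged.

To construct it, let $\Delta=\mathbf Q\cap H$. Let $\psi$ be a radial bi-Lipschitz homeomorphism of $\mathbb R^m$ equal to $y/\rho$ for $|y|\le\rho/2$ and to $y$ for $|y|\ge1$. Consider the map
$$(x,y)\mapsto\big(x,\ d(x)\,\psi(y/d(x))\big)$$
on $U(\Delta,1)$, extended by the identity. It is Lipschitz, and so is its inverse, which has the same form. It maps $U(\Delta,\rho/2)$ onto $U(\Delta,1/2)$ by $(x,y)\mapsto(x,y/\rho)$. Take as cells the preimages of the Whitney cubes of $U(\Delta,1/2)$. The sum (2) for these Whitney cubes does not depend on $\rho$. Transporting this move to each cell has the stated effect.

**The procedure.** We perform one round for each $i=2,\dots,n$. A round begins with all entries of $b$ equal, say to $\beta$.

For $l=n+1,\dots,N$ in turn, cut in direction $i$ and then swap $i$ with $l$. Just before each swap we have $b_i=\beta/k$, $b_l=\beta$, and $b_j=\beta$ for the other $j\le n$, so the swap is allowed. After these $m$ cuts and swaps, $b_j=\beta$ for $j\le n$ and $b_l=\beta/k$ for $l>n$. End the round by cutting once in each direction $1,\dots,n$.

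All entries of $b$ now equal $\beta/k$. The round has multiplied $\mu$ by $k^{m+n}=k^N$. It has divided $a_i$ by $k^{m+1}$, and the other $a_j$ with $j\le n$ by $k$.

After the $n-1$ rounds we have $\mu=k^{N(n-1)}$ and
$$a_1=\dots=a_n=k^{-m-(n-1)}=k^{1-N},\qquad a_{n+1}=\dots=a_N=1.$$
Thin by $\rho=k^{1-N}$. Now all entries of $a$ equal $k^{1-N}$, and all entries of $b$ are equal. So the cells are cubes of side $\lambda k^{1-N}$, and the linear parts are scalar multiples of the matrices $V$. This proves the lemma. ∎

The exponent of $k$ in Lemma 5 is negative exactly when $s>s_*$.

## 5. Proof of Theorem A

**Proposition 6.** *For every $\kappa>0$ there are $L\ge1$ and $\tau\in(0,1)$ with the following property. If $f$ is $2$-regular on a cube $Q$, there is an $L$-bi-Lipschitz move $\Psi$ on $Q$, whose cells are cubes, such that:*

1. *$f\circ\Psi$ is $2$-regular on every cell;*
2. *$\tau Q$ is a cell, called the central cell, and $\Psi(\tau Q)=\frac12Q$;*
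3. *the other cells satisfy $\sum\ell(Q')^s\le\kappa\,\ell(Q)^s$.*

*Proof.* We may assume $Q=\mathbf Q$. Let $k\ge4$, $\delta=k^{-m}$ and $\tau=1-\delta$. Let $h$ be the piecewise linear function interpolating $h(0)=0$, $h(\tau)=\frac12$, $h(1)=1$, with $h(t)=t$ for $t\ge1$. The map
$$g(z)=h(|z|_\infty)\,z/|z|_\infty$$
is bi-Lipschitz and is the identity outside the interior of $\mathbf Q$.

On $\tau\mathbf Q$ we have $g(z)=z/(2\tau)$. If $f$ has scale $\sigma$, then $f\circ g$ is $2$-regular on $\tau\mathbf Q$ with scale $\sigma/(2\tau)$. We make no further change in this cell.

The rest of $\mathbf Q\cap H$ is covered by the $2n$ regions $\{\tau\le\pm x_i=|z|_\infty\le1\}$, $i\le n$, which have disjoint interiors. By symmetry it suffices to treat the region where $x_1=|z|_\infty$. In the coordinates $w=(w_1,w')=\Gamma(z-e_1)$ it becomes
$$\Omega=\{-1\le w_1\le0,\ |w'|_\infty\le1+\delta w_1\},$$
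and $g(z)=\gamma(w)$, where
$$\gamma(w)=\Big(1+\frac{w_1}2\Big)\Big(1,\ \frac{w'}{1+\delta w_1}\Big).$$
On $\Omega$, the first and second derivatives of $\gamma$ are bounded independently of $k$, and its Jacobian is at least $2^{-N}$. So $\gamma$ is $M_0$-regular on every cube in $\Omega$, with $M_0=M_0(N)$.

Let $\Delta=\Omega\cap H$. Since $d\le\frac12$ on $\Delta$, we have $U(\Delta,1)\subset\Omega$. By (2), the side lengths $r$ of the Whitney cubes of $U(\Delta,1)$ satisfy $\sum r^s\le C$. In the coordinates $z$ these cubes are boxes with sides $r(\delta,1,\dots,1)$. These boxes, from all $2n$ regions, together with $\tau\mathbf Q$, make $g$ a move.

Refine this move by applying a homothetic copy of Lemma 5 in each non-central cell, and call the result $g_1$. On each new non-central cell, $g_1$ is $\gamma$ composed with an affine $C$-regular map into a Whitney cube. By (3), applied twice, $f\circ g_1$ is $M_1$-regular on that cell, with $M_1$ independent of $k$ and $f$.

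Refine once more, using Lemma 4 with $M=M_1$ in each non-central cell. The resulting move satisfies 1 and 2. Its non-central cells satisfy
$$\sum\ell(Q')^s\le C'k^{N(n-1)-(N-1)s},$$
with $C'$ independent of $k$ and $f$. Since $s>s_*$, we can fix $k$ so that 3 holds. The bi-Lipschitz constant is then bounded independently of $f$. ∎

### The iteration

Given $\alpha$ and $p$, fix $s\in(s_*,\alpha)$ and put
$$\beta=(\alpha-s)/p,\qquad\vartheta=(1-2^{-N-1})^{1/N}.$$
Choose $\kappa>0$ with $q:=\vartheta^\beta+\kappa<1$, and take $L,\tau$ from Proposition 6.

Let $F_0=\mathrm{id}$, and let $\mathcal Q_0$ consist of the unit cubes whose traces on $H$ form the integer grid. Suppose that $F_j$ is bi-Lipschitz and is $2$-regular on each $Q\in\mathcal Q_j$. Apply Proposition 6 in each such $Q$ and glue the moves to a map $\Psi_j$. Put $F_{j+1}=F_j\circ\Psi_j$, and let $\mathcal Q_{j+1}$ consist of all the cells. We call the cells in $Q$ its *children*. Their sides are at most $\max(\tau,\kappa^{1/s})\ell(Q)$, and this factor is less than $1$.

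Inside the cubes of $\mathcal Q_j$, the ratio of the extreme singular values of $DF_{j+1}$ is at most $2L^2$ almost everywhere. Outside them $F_{j+1}=F_j$, and hence $DF_{j+1}=DF_j$ almost everywhere there. By induction the maps $F_j$ are uniformly quasiconformal. They are all the identity on $\{|y|_\infty\ge\frac12\}$. By (Q2), a subsequence converges to a quasiconformal homeomorphism $F$.

If $Q\in\mathcal Q_j$, then $F_i(Q)=F_j(Q)$ for all $i\ge j$. Hence $F(Q)\subset F_j(Q)$.

### Sizes of images

Put $R(Q)=1$ for $Q\in\mathcal Q_0$. For a child $Q'$ of $Q$, put $R(Q')=\vartheta R(Q)$ if $Q'$ is central, and $R(Q')=R(Q)$ otherwise.

If $f$ is $2$-regular on $Q$, its Jacobian varies there by a factor of at most $2^N$. So the volumes satisfy $|f(Q\setminus\frac12Q)|\ge2^{-N-1}|f(Q)|$, that is, $|f(\frac12Q)|\le\vartheta^N|f(Q)|$. By induction, $|F_j(Q)|\le R(Q)^N$ for $Q\in\mathcal Q_j$. The scale of $F_j$ on $Q$ is therefore at most $R(Q)/\ell(Q)$, which gives
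$$\sup_Q\|DF_j\|\le2R(Q)/\ell(Q),\qquad\operatorname{diam}F(Q)\le2\sqrt N\,R(Q). \tag{4}$$

### The exceptional set

By Proposition 6,
$$\sum_{Q'\text{ child of }Q}\ell(Q')^sR(Q')^\beta\le q\,\ell(Q)^sR(Q)^\beta.$$
For $\Lambda\in\mathbb N$, call $Q$ *$\Lambda$-bad* if $R(Q)>\Lambda\ell(Q)^p$. Such a cube satisfies $\ell(Q)^\alpha\le\Lambda^{-\beta}\ell(Q)^sR(Q)^\beta$. Summing over all generations of descendants of one cube of $\mathcal Q_0$, we get
$$\sum_{Q\ \Lambda\text{-bad}}\ell(Q)^\alpha\le\frac{\Lambda^{-\beta}}{1-q}. \tag{5}$$

Let $Z$ be the set of points of $H$ that lie in some cube of the construction but in none of its children. It is Borel and $\mathcal H^s$-null. Let $S_\Lambda$ be the union of $Z$ and the traces on $H$ of all $\Lambda$-bad cubes, and put $S=\bigcap_\Lambda S_\Lambda$. By (5), $\mathcal H^\alpha(S)=0$.

Let $x\in H\setminus S_\Lambda$. Then $x$ lies in a chain of successive children $Q^0\supset Q^1\supset\cdots$, with $Q^0\in\mathcal Q_0$, none of which is $\Lambda$-bad. Given $0<|z-x|\le1$, choose $j$ with $\ell(Q^{j+1})<|z-x|\le\ell(Q^j)$. By (Q1) and (4),
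$$|F(z)-F(x)|\le C\operatorname{diam}F(Q^j)\le C'R(Q^{j+1})\le C'\Lambda|z-x|^p. \tag{6}$$
This proves (1).

By (6), the image of a bounded part of $H\setminus S_\Lambda$ is covered by $O(r^{-n})$ sets of diameter $O(r^p)$. It therefore has upper box dimension at most $n/p$. Since $F(H\setminus S)$ is a countable union of such images, part (i) follows.

For (ii), use (5) to fix $\Lambda$ with $\mathcal H^\alpha_\infty(S_\Lambda\cap[0,1]^n)<\varepsilon$. Repeat the construction, omitting the moves in the $\Lambda$-bad cubes and in all their descendants. The new maps are still uniformly quasiconformal. On a cube of $\mathcal Q_j$ with no bad ancestor, the map $F_j$ is unchanged. So (4) holds on such cubes, and (6) holds for $x\notin S_\Lambda$.

Wherever a move is performed, (4) gives $\|DF_j\|\le2\Lambda\ell(Q)^{p-1}\le2\Lambda$, and hence $\|DF_{j+1}\|\le2L\Lambda$. By induction all the maps, and their limit, are $2L\Lambda$-Lipschitz. Take $S=S_\Lambda$. ∎

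## 6. Proof of Theorem B

In this section, $Q$ denotes a closed dyadic subcube of $I=[0,1]^n$, and $D(Q)=\operatorname{diam}f(Q)$.

**A summability estimate.** We claim that
$$\sum_QD(Q)^q<\infty\qquad\text{for some }q\in(1,N). \tag{7}$$
The set $I$ is porous in $\mathbb R^N$. By (Q4), there is $q'\in(1,N)$ larger than the upper box dimension of $f(I)$.

By quasisymmetry there is $j_0$ such that $D(Q')\le D(Q)/2$ whenever $Q'\subset Q$ lies at least $j_0$ generations below $Q$. Sorting by generation modulo $j_0$, we can therefore split the cubes with $r<D(Q)\le2r$ into $j_0$ families of non-overlapping cubes.

If $Q,Q'$ do not overlap and have centres $c,c'$, then $D(Q)\le2\eta(\sqrt n)|f(c)-f(c')|$. So in each family the images of the centres are separated by a constant multiple of $r$, and the family has $O(r^{-q'})$ members. Summing over dyadic values of $r$ gives (7) for any $q\in(q',N)$.

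**A lower bound for covers.** Let $c_0>0$ be the distance between the images of the faces $\{x_1=0\}$ and $\{x_1=1\}$. Let $\mathcal F$ be any cover of $I$ by dyadic cubes. For each segment crossing $I$ in direction $e_1$, the sum of $D(Q)$ over the cubes of $\mathcal F$ meeting it is at least $c_0$. Integrating over the segments gives
$$\sum_{Q\in\mathcal F}\ell(Q)^{n-1}D(Q)\ge c_0. \tag{8}$$

**Conclusion.** Let $\varepsilon>0$. Since $q<N$, we have $(n-1)q/(q-1)>s_*\ge\dim_HS$. So $S\cap I$ has a dyadic cover $\mathcal F_1$ with $\sum\ell(Q)^{(n-1)q/(q-1)}<\varepsilon$. By Hölder's inequality and (7),
$$\sum_{\mathcal F_1}\ell(Q)^{n-1}D(Q)\le C\varepsilon^{1-1/q}.$$

Suppose that $\mathcal H^n(f(I\setminus S))=0$. Cover $I\setminus S$ by sets $E_j\subset I$ of positive diameter with $\sum(\operatorname{diam}f(E_j))^n<\varepsilon$. Each $E_j$ is covered by boundedly many dyadic cubes that meet it and have comparable diameter. By quasisymmetry these satisfy $D(Q)\le C\operatorname{diam}f(E_j)$. Keeping only the maximal cubes, we get a non-overlapping cover $\mathcal F_2$ of $I\setminus S$ with $\sum D(Q)^n\le C\varepsilon$. Since $\sum_{\mathcal F_2}\ell(Q)^n\le1$, Hölder's inequality gives
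$$\sum_{\mathcal F_2}\ell(Q)^{n-1}D(Q)\le C\varepsilon^{1/n}.$$
For small $\varepsilon$, the cover $\mathcal F_1\cup\mathcal F_2$ contradicts (8). ∎

## 7. Proof of Theorem C

Locally, after an isometry, a $C^1$ submanifold lies in the image of $H$ under a map $(x,y)\mapsto(x,y+\varphi(x))$, where $\varphi$ has arbitrarily small Lipschitz constant. At the cost of decreasing $K_0$, we may thus assume $\Sigma=H$.

In this section $c,C$ depend only on $n,N$, and $|\cdot|$ is the Euclidean norm on matrices and tensors. The operators $\nabla$ and $\Delta$ act in $x\in\mathbb R^n$.

### Step 1. The heat extension

Let $\Phi_t$ be the heat kernel on $\mathbb R^n$. Consider the $N\times n$ matrix
$$A(x,t)=D_x(\Phi_t*F|_H)(x).$$
Its entries solve the heat equation. Let $\mathcal C$ be the compact set of $N\times n$ matrices $O$ with $O^TO=I/n$.

Given $\varepsilon\in(0,1)$, we can choose $K_0\in(1,2)$ so that for all $x$ and $t$,
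$$\operatorname{dist}(A/|A|,\mathcal C)\le\varepsilon,\qquad\sqrt t\,|\nabla A|+t|\nabla^2A|\le\varepsilon|A|, \tag{9}$$
$$C^{-1}|A(x,t)|\le t^{-1/2}|F(x+\sqrt t\,e_1)-F(x)|\le C|A(x,t)|. \tag{10}$$

Indeed, by translation and scaling it suffices to treat $x=0$, $t=1$, $F(0)=0$, $|F(e_1)|=1$. By (Q1), such maps obey a uniform polynomial growth bound. By (Q2) and (Q3), any sequence of them with dilatations tending to $1$ has a subsequence converging to an orthogonal map. By dominated convergence, $A$ and its derivatives at $(0,1)$ converge to those of this linear map. This proves (9) and (10).

By (10) and (Q1), $|A|^{\pm1}$ grows at most polynomially in $x$, uniformly for $t\in[\tau,1]$ when $\tau>0$. All integrals below carry the weight
$$\psi(x)=\exp\big(-\varepsilon\sqrt{1+|x|^2}\big),\qquad|\nabla\psi|+|\nabla^2\psi|\le C\varepsilon\psi.$$
They therefore converge, and integration by parts in $x$ is justified.

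### Step 2. An algebraic inequality

For $N\times n$ matrices $A,X$, with $A$ of rank $n$, put $J(A)=\det(A^TA)^{1/2}$, $A^+=(A^TA)^{-1}A^T$, and
$$W(A)=J(A)^{2n}\big(|A|/\sqrt n\big)^{-n(2n+1)},\qquad\mathcal N_A(X)=\operatorname{tr}\big((A^+X)^2\big)-\big(\operatorname{tr}(A^+X)\big)^2.$$
The function $W$ is homogeneous of degree $-n$. When $A/|A|$ lies in a small fixed neighbourhood of $\mathcal C$, it is comparable to $|A|^{-n}$, and we claim that
$$-D^2W(A)[X,X]\ge c|A|^{-n-2}|X|^2+2nW(A)\,\mathcal N_A(X). \tag{11}$$

By homogeneity, continuity and invariance under $O(N)$, it suffices to check this at $A=\binom I0$. Write $X=\binom Bb$ with $B$ square. Up to $O(h^3)$,
$$\log J(A+hX)=h\operatorname{tr}B+\tfrac{h^2}2\big(|b|^2-\operatorname{tr}(B^2)\big),$$
$$n\log\frac{|A+hX|}{\sqrt n}=h\operatorname{tr}B+\tfrac{h^2}2\big(|X|^2-\tfrac2n(\operatorname{tr}B)^2\big).$$
Here $W(A)=1$ and $A^+X=B$, so
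$$-D^2W(A)[X,X]-2n\,\mathcal N_A(X)=|b|^2+(2n+1)|B|^2+\Big((2n+1)\big(1-\tfrac2n\big)-2\Big)(\operatorname{tr}B)^2.$$
This is at least $|X|^2$, because $n\ge2$ and $(\operatorname{tr}B)^2\le n|B|^2$. This proves (11).

We also have
$$\mathcal N_A(X)=\sum_{i,j,a,a'}A^+_{ia}A^+_{ja'}\,(X_{aj}X_{a'i}-X_{ai}X_{a'j}).$$
Return to $A=A(x,t)$, and note that $\partial_kA_{aj}=\partial_jA_{ak}$. It follows that $2n\psi W(A)\sum_k\mathcal N_A(\partial_kA)$ is a finite sum of terms
$$\omega\,[v,v'],\qquad\text{where}\quad[v,v']=\partial_iv\,\partial_jv'-\partial_jv\,\partial_iv'. \tag{12}$$
Here $v,v'$ are entries of $A$, and $\omega$ is $\psi$ times a fixed smooth function of $A$, homogeneous of degree $-n-2$.

### Step 3. An energy bound

Fix $\tau\in(0,1)$, and let $\iint$ denote integration over $\mathbb R^n\times[\tau,1]$. Put $w=\psi|A|^{-n-2}$ and
$$\mathcal E(t)=\int\psi W(A)\,dx,\qquad I_1=\iint w|\nabla A|^2,\qquad I_2=\iint tw|\nabla^2A|^2,$$
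$$\mathcal R=I_1+\mathcal E(\tau)+\mathcal E(1).$$
We first show that each term (12) has integral at most $C\varepsilon\mathcal R$ in absolute value.

Let $\omega$ be one of the weights in (12), or $w$ itself. By (9), for $t\le1$,
$$|\omega|\le Cw,\qquad\sqrt t\,|\nabla\omega|+t|\partial_t\omega|+t|\Delta\omega|\le C\varepsilon w.$$
If $g,h$ are entries of $\nabla A$, then $(\partial_t-\Delta)(gh)=-2\nabla g\cdot\nabla h$. Hence
$$\frac d{dt}\int t\omega gh=\int\omega gh+\int t(\partial_t\omega+\Delta\omega)gh-2\int t\omega\,\nabla g\cdot\nabla h.$$
Also $|t\omega gh|\le C\varepsilon^2\psi W(A)$, by (9). Integrating in $t$ gives
$$\Big|\iint\omega gh-2\iint t\omega\,\nabla g\cdot\nabla h\Big|\le C\varepsilon\mathcal R. \tag{13}$$
Taking $\omega=w$ and $g=h$, and summing over the entries, we find $I_2\le C\mathcal R$.

Now apply (13) to both products in $[v,v']$, and use the identity $\int\omega[g,h]\,dx=-\int g[\omega,h]\,dx$. We obtain
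$$\Big|\iint\omega[v,v']\Big|\le2\sum_l\Big|\iint t\,\partial_lv\,[\omega,\partial_lv']\Big|+C\varepsilon\mathcal R\le C\varepsilon\sqrt{I_1I_2}+C\varepsilon\mathcal R\le C\varepsilon\mathcal R. \tag{14}$$

By the chain rule, $(\partial_t-\Delta)W(A)=-\sum_kD^2W(A)[\partial_kA,\partial_kA]$. So (11) and (14) give
$$\mathcal E(1)-\mathcal E(\tau)=\iint\psi\,(\partial_t-\Delta)W(A)+\iint W(A)\Delta\psi\ \ge\ cI_1-C\varepsilon\mathcal R-C\int_\tau^1\mathcal E.$$
Fix $\varepsilon=\varepsilon(n,N)$ small enough to absorb the terms $I_1$ and $\mathcal E(\tau)$ in $\mathcal R$. This fixes $K_0$, and yields
$$\mathcal E(\tau)+I_1\le C\mathcal E(1)+C\int_\tau^1\mathcal E.$$
By Gronwall's inequality,
$$\sup_{0<t\le1}\mathcal E(t)+\int_0^1\!\!\int w|\nabla A|^2\,dx\,dt\le C\mathcal E(1). \tag{15}$$

### Step 4. A maximal estimate

Put $u=\psi W(A)$ and $G=(\partial_t-\Delta)u$. Then $|G|\le C(w|\nabla A|^2+u)$. By (15), the functions
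$$h_\tau=u(\cdot,\tau)+\int_0^1|G(\cdot,r)|\,dr$$
satisfy $\|h_\tau\|_{L^1}\le C\mathcal E(1)$ for all $\tau\in(0,1)$.

Let $\tau\le t\le1$. By (9) we have $\sqrt t\,|\nabla\log u|\le C$, and so $u(\cdot,t)\le C\,\Phi_t*u(\cdot,t)$. Duhamel's formula gives
$$\Phi_t*u(\cdot,t)=\Phi_{2t-\tau}*u(\cdot,\tau)+\int_\tau^t\Phi_{2t-r}*G(\cdot,r)\,dr\le2^{n/2}\,\Phi_{2t}*h_\tau,$$
since $\Phi_{t'}\le2^{n/2}\Phi_{2t}$ for $t\le t'\le2t$. The right side is at most a constant times the Hardy–Littlewood maximal function of $h_\tau$. Hence
$$\big|\{x:\sup_{\tau\le t\le1}u(x,t)>\lambda\}\big|\le C\mathcal E(1)/\lambda\qquad(\lambda>0).$$

Let $\tau\to0$ and then $\lambda\to\infty$. We find that $\sup_{0<t\le1}u(x,t)<\infty$ for almost every $x$. Equivalently, $\inf_{0<t\le1}|A(x,t)|>0$. By (10) and (Q1), for each such $x$ there is $c_x>0$ with
$$|F(z)-F(x)|\ge c_x|z-x|\qquad(|z-x|\le1).$$
This is the first assertion. It also shows that, up to a null set, $H$ is a countable union of sets on whose images $F^{-1}$ is Lipschitz. So $\mathcal H^n(F(E))=0$ implies $\mathcal H^n(E)=0$ for $E\subset H$. ∎
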